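\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{Remarks}{Remarks}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mm}{\mathbf{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A Multidimensional Version of the Menshov--Konyagin Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A multiple trigonometric series
\[
\sum_{n\in\ZZ^d}c_ne^{in\cdot x},
\]
summed over balls, cubes or the dilates of any symmetric convex polytope, cannot converge to $+\infty$ on a set of positive measure. Hence, in every dimension, the functions representable almost everywhere are exactly the measurable functions which are finite almost everywhere. On the circle we also find all sequences $n_k$ along which partial sums can tend to $+\infty$ almost everywhere, and all those along which series with positive spectrum represent every finite measurable function almost everywhere. In both cases the condition is that $n_{k+1}/n_k$ be unbounded.
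\end{abstract}
\maketitle

\section{Lusin's Problem}

Let $\TT=\RR/2\pi\ZZ$, and let $\mm$ be normalized Lebesgue measure on $\TT$ or $\TT^d$. In 1915 N.~N.~Lusin asked which measurable functions $f:\TT\to[-\infty,+\infty]$ are sums of trigonometric series converging almost everywhere (a.e.). Menshov showed that all finite functions are, and that infinite values may be admitted if one asks only for convergence in measure; see \cite[ch.~XV]{Ba} and the survey \cite{TO}. The answer was completed in 1988 by Konyagin \cite{Ko}, who proved that no series converges to $+\infty$ on a set of positive measure.

Kozma and Olevski\u\i{} \cite{KO1,KO2} found a second difference between the two kinds of convergence. Positive frequencies suffice for representation in measure, even of infinite functions, but not for representation a.e.

Below we solve Lusin's problem in all dimensions. The same method shows along which subsequences of partial sums the two differences persist.

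\section{Multiple Series}

A series is called \emph{real} if $c_{-n}=\overline{c_n}$. A norm $\rho$ on $\RR^d$ defines the partial sums
\[
S_R(x)=\sum_{\rho(n)\le R}c_ne^{in\cdot x},\qquad x\in\TT^d .
\]

\begin{defn*}
The norm $\rho$ is \emph{admissible} if $\rho(\xi)=\max_{j\le J}|A_j\xi|$ for some real $d\times d$ matrices $A_1,\dots,A_J$, possibly singular. Here $|\cdot|$ is the Euclidean norm.
\end{defn*}

Spherical and cubic sums are of this kind, as are sums over the dilates of any convex polytope symmetric about the origin.

Menshov's theorem on finite functions is known in several variables for the classical methods of summation; see Arutyunyan \cite{Ar}. For $d\ge2$ we know of no earlier counterpart of Konyagin's theorem, either for spheres or for cubes. Our main result provides one.

\begin{thm}\label{main}
Let $\rho$ be admissible. For every real series and almost every $x\in\TT^d$, either the sums $S_R(x)$ are bounded, or
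\[
\liminf_{R\to\infty}S_R(x)=-\infty\quad\text{and}\quad\limsup_{R\to\infty}S_R(x)=+\infty .
\]
In particular, the set where $S_R\to+\infty$ has measure zero.
\end{thm}

This leads to a complete description of the representable functions.

\begin{thm}\label{repr}
Let $\rho$ be admissible. A function $f:\TT^d\to[-\infty,+\infty]$ is the a.e.\ limit of the sums $S_R$ of some real series if and only if it is measurable and finite a.e.
\end{thm}

\begin{Remarks}\
\begin{enumerate}
\item Nothing is assumed about the coefficients. This matters: even a series converging everywhere by squares may have coefficients of any subexponential growth \cite{AW}.
\item Convergence by rectangles, restricted or not, implies convergence by cubes. So it too cannot give $+\infty$ on a set of positive measure.
\item Konyagin's theorem is the case $d=1$, and is not used in the proof. Our model is Doob's stopping argument for martingales, which underlies the corresponding results for Haar and Walsh series \cite{TA,Gu}. Trigonometric partial sums do not form a martingale, but they turn out to satisfy an exact stopping identity (Lemma~\ref{stop}). Admissibility is needed to construct the averaging kernel in that identity, and we do not treat other norms.
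\end{enumerate}
\end{Remarks}

\section{Lacunary Partial Sums and the Analytic Case}

In this section $d=1$, $S_N=\sum_{|n|\le N}c_ne^{int}$, and $n_0<n_1<\dots$ are positive integers. A series converging in measure converges a.e.\ along some subsequence. We ask how dense this subsequence can be. Konyagin's theorem on the value $+\infty$ turns out to need only a Hadamard sequence of partial sums.

\begin{thm}\label{lac}
Let $n_{k+1}/n_k=O(1)$. Suppose that a real series satisfies at least one of the conditions
\begin{enumerate}
\item[(a)] $\limsup_{n\to\infty}|c_n|^{1/n}\le1$;
\item[(b)] $S_{n_k}$ has a limit, finite or infinite, a.e.\ on $\TT$.
\end{enumerate}
Then the set where $S_{n_k}\to+\infty$ has measure zero.
\end{thm}

The same sequences are enough for an a.e.\ form of Abel's theorem, and so for uniqueness.

\begin{thm}\label{abel}
Let $n_{k+1}/n_k=O(1)$ and $c_n=0$ for $n<0$. Suppose that $S_{n_k}$ converges a.e.\ to a finite function $f$. Then $\sum c_n\zeta^n$ converges for $|\zeta|<1$, and its sum has non-tangential limit $f(t)$ at $e^{it}$ for a.e.\ $t$. If $f$ vanishes on a set of positive measure, then all $c_n$ vanish.
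\end{thm}

The condition on $n_k$ in these two theorems is exact.

\begin{thm}\label{equiv}
The following properties of $\{n_k\}$ are equivalent:
\begin{enumerate}
\item $\sup_k n_{k+1}/n_k=\infty$;
\item every measurable $f:\TT\to\CC$ is the a.e.\ limit of the sums $S_{n_k}$ of a series with positive spectrum;
\item $S_{n_k}\to0$ a.e.\ for some non-zero series with positive spectrum;
\item $S_{n_k}\to+\infty$ a.e.\ for some real series.
\end{enumerate}
When they hold, the series can be chosen with $c_n\to0$.
\end{thm}

\begin{Remarks}\
\begin{enumerate}
\item Theorem~\ref{lac} is false if both (a) and (b) are dropped. The polynomial
\[
H_n(t)=1-(1-e^{it})^n\sum_{j=0}^n\binom{n+j-1}{j}e^{ijt}
\]
has spectrum in $(n,2n]$ and satisfies $|1-H_n(t)|\le|4t|^n$. So the series $\sum_k\re H_{2^k}$ has $S_{2^k}\to+\infty$ for $|t|<\frac14$.
\item Gardiner and Manolaki \cite{GM} proved that the limit of a subsequence of Taylor sums and the non-tangential limit agree a.e.\ on the set where both exist. The point of Theorem~\ref{abel} is the existence of the second limit.
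\item Bary conjectured that Cantor's uniqueness theorem holds along sequences of exponential growth; see \cite[\S1.2]{KO3}. For positive spectrum, uniqueness is announced there when $n_{k+1}-n_k\le n_k/\log^2n_k$. Theorem~\ref{abel} gives it for all bounded ratios, and under convergence a.e.\ instead of everywhere. The constructions in Theorem~\ref{equiv} are simple consequences of the lemmas of \cite{KO2}; the new part is the necessity of (1).
\end{enumerate}
\end{Remarks}

\section{Preliminaries}

We identify functions, sets and measures on $\TT^d$ with periodic ones on $\RR^d$. For points of the torus, $|x-x'|$ is the flat distance. We often use the maximum principle for a subharmonic function which is bounded above in a half-plane.

By the theorems of Lebesgue and Egorov, for a measurable $K\subset\TT^d$ and $\gamma>0$ there is $K_0\subset K$ with $\mm(K\setminus K_0)<\gamma$ such that
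\begin{equation}\label{dens}
\frac{\mm(B(x,r)\setminus K)}{\mm B(x,r)}\to0\quad\text{as }r\to0,\text{ uniformly in }x\in K_0 .
\end{equation}

\subsection{A simultaneous Bernstein inequality}
The first lemma is related to the classical weak type estimate for the logarithmic derivative of a polynomial. It will control polynomials of all degrees outside a single exceptional set.

\begin{lem}\label{lip}
For every $d$ and $\gamma>0$ there is $C=C(d,\gamma)$ with the following property. Let $W$ be continuous and plurisubharmonic on $\CC^d$, $2\pi$-periodic in each variable, and let
\begin{equation}\label{growth}
0\le W(z)\le B+\sum_i|\im z_i|
\end{equation}
for some $B$. Then the closed set
\[
G=\{x\in\TT^d:\ W(x+z)\le W(x)+C|z|\ \text{ for all }z\in\CC^d\}
\]
has measure at least $1-\gamma$.
\end{lem}

\begin{proof}
First let $d=1$, and put $v(e^{iz})=W(z)-\im z$. Then $v(\zeta)\le B+2\log^+|\zeta|$. So $v$ extends to a subharmonic function on $\CC$, its Riesz measure $\sigma$ has mass at most $2$, and
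\[
v(\zeta)=\mathrm{const}+\int\log\frac{|\zeta-w|}{1+|w|}\,d\sigma(w).
\]
For $|\zeta|=1$ define
\[
\tau(\zeta)=\sup_{r>0}\Big|\int_{|w-\zeta|>r}\frac{d\sigma(w)}{\zeta-w}\Big|+3\sup_{r>0}\frac{\sigma\{|w-\zeta|\le r\}}{r}.
\]
Both maximal operators map finite measures in the plane boundedly into weak $L^1$ of the circle. For the second this follows from Vitali's lemma; for the first see \cite[Theorem~2.21]{To}. Thus $\mm\{\tau>s\}\le C_0/s$ with an absolute $C_0$.

Let $\zeta'\ne0$ and $r=|\zeta'-\zeta|>0$. In the formula
\[
v(\zeta')-v(\zeta)=\int\log\Big|1+\frac{\zeta'-\zeta}{\zeta-w}\Big|\,d\sigma(w)
\]
use $\log|1+u|\le\re u+\frac12|u|^2$ when $|w-\zeta|>r$, and bound the integrand by $\log(2r/|w-\zeta|)$ otherwise. Integration in the distance $|w-\zeta|$ gives $v(\zeta')-v(\zeta)\le r\tau(\zeta)$. Hence, with $\tau=\tau(e^{ix})$,
\[
W(x+z)\le W(x)+(e\tau+1)|z|,\qquad|\im z|\le1 .
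\]
By periodicity $W\le W(x)+\pi(e\tau+1)$ on $\RR$, and by the maximum principle $W(z)\le\max_\RR W+|\im z|$. So $W(x+z)\le W(x)+(9\tau+5)|z|$ for all $z\in\CC$. This settles the case $d=1$.

In general take $C'=\max\{2,C(1,\gamma/d)\}$ and define
\[
W_0=W,\qquad W_i(z)=\sup_{w\in\CC}\big(W_{i-1}(z+we_i)-C'|w|\big).
\]
By induction each $W_i$ satisfies \eqref{growth}, and the supremum may be restricted to a locally bounded range of $w$. So $W_i$ is continuous, periodic and plurisubharmonic. By the case $d=1$ and Fubini's theorem, $W_i=W_{i-1}$ on $\TT^d$ outside a set of measure at most $\gamma/d$. Thus $W_d=W$ on a set of measure at least $1-\gamma$. Since $W_d(x)=\sup_z(W(x+z)-C'\sum|z_i|)$, we may take $C=C'\sqrt d$.
\end{proof}

\subsection{A covering lemma}

\begin{lem}\label{cover}
Let $W,G,C$ be as in Lemma~\ref{lip}, let $E\subset G$ with $\mm E\ge\gamma$, and let $L\ge1$. Suppose that to each $x\in E$ there corresponds $r(x)\in(0,1/2L)$ with $W(x)\le h_0r(x)$. Then there are finitely many points $x_j\in E$, with $r_j=r(x_j)$, and a positive function $\omega$ on $\TT^d$ with Lipschitz constant at most $1/L$, such that
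\begin{enumerate}
\item the balls $|x-x_j|\le Lr_j$ are disjoint, and $\omega=r_j$ on the $j$-th ball;
\item $\sum r_j^d\ge b\gamma L^{-d}$, where $b>0$ depends only on $d$;
\item $W\le(h_0+CL)\omega$ and $\omega\ge\dist(\cdot,E)/L$ on $\TT^d$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover a compact subset of $E$ of measure at least $\gamma/2$ by finitely many open balls $B(x,2Lr(x))$. Choose a disjoint subfamily whose triples still cover it. This gives (2), and $|x_i-x_j|\ge2L(r_i+r_j)$ for $i\ne j$. Put
\[
\omega(x)=\min_j\max\{r_j,\ |x-x_j|/L\}.
\]
If $|x-x_j|\le Lr_j$, the $j$-th term equals $r_j$ and the others are at least $r_j$, which gives (1). For (3), use $W(x)\le h_0r_j+C|x-x_j|$ with the minimizing $j$.
\end{proof}

\subsection{Menshov polynomials}
For the constructions we quote Lemmas 2.1 and 2.2 of \cite{KO2}. The first is a version of a lemma of K\"orner.

\begin{lem}\label{poly}
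Let $\epsilon,\delta>0$.
\begin{enumerate}
\item There is a trigonometric polynomial $Q$ on $\TT$ with $\widehat Q(0)=0$, $\|\widehat Q\|_\infty<\delta$ and $\mm\{|Q-1|>\delta\}<\epsilon$, whose partial sums are bounded by an absolute constant times $1/\epsilon$.
\item There is a polynomial $Q_+$ with positive spectrum such that $\mm\{|Q_+-1|>\epsilon\}<\epsilon$.
\end{enumerate}
\end{lem}

\section{Proofs for Multiple Series}

Multiplying $\rho$ by a constant, we assume that $\rho(\xi)\ge\max|\xi_i|$. The set $\Sigma=\{\rho(n):n\in\ZZ^d\setminus\{0\}\}$ has finitely many points in each bounded interval. For $\lambda\in\Sigma$ put
\[
\Delta_\lambda(x)=\sum_{\rho(n)=\lambda}c_ne^{in\cdot x}.
\]

\subsection{The stopping identity}
Let $\beta$ be the uniform probability measure on the unit ball of $\RR^d$. Its Fourier transform is radial and vanishes on some sphere $|\xi|=t_0$. The image of $\beta$ under $y\mapsto t_0A_j^{T}y$ has $0$ in its support, and its Fourier transform vanishes where $|A_j\xi|=1$. Convolve these $J$ images with a smooth compactly supported probability density which is positive at $0$.

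We obtain a smooth probability density $\nu$, supported in some ball $|y|\le a$ with $a\ge1$, such that $\nu(0)>0$ and $\widehat\nu=0$ on $\{\rho=1\}$. Therefore
\begin{equation}\label{kill}
\int\Delta_\lambda(x+y/\lambda)\,\nu(y)\,dy=0\qquad(x\in\TT^d,\ \lambda\in\Sigma).
\end{equation}

\begin{lem}\label{stop}
Let $\omega$ be a positive function on $\TT^d$ with Lipschitz constant at most $1/2a$. For $x\in\TT^d$ and $|y|\le a$ the equation $s=\omega(x-sy)$ has a unique solution $s=s(x,y)$. It satisfies $s\ge\frac23\omega(x)$, and
\[
\iint S_{1/s(x,y)}(x)\,\nu(y)\,dy\,d\mm(x)=c_0 .
\]
\end{lem}

\begin{proof}
The map $s\mapsto\omega(x-sy)$ is a contraction with constant $\frac12$. So the solution is unique and continuous in $(x,y)$, and $|s-\omega(x)|\le s/2$. Since $s-\omega(x-sy)$ increases strictly with $s$,
\[
\lambda\le1/s(x,y)\iff\omega(x-y/\lambda)\le1/\lambda .
\]
After a translation in $x$, the contribution of $\Delta_\lambda$ to the double integral becomes
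\[
\int_{\{\omega\le1/\lambda\}}\int\Delta_\lambda(x+y/\lambda)\,\nu(y)\,dy\,d\mm(x),
\]
which is zero by \eqref{kill}. Only finitely many $\lambda$ occur.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose the theorem fails. After changing the sign of the series if necessary, and adding a constant, we have a compact set $K$ with $\mm K=4\gamma>0$ such that
\[
S_R(x)\ge0\ \text{ for all }R\ge0,\qquad\sup_RS_R(x)=\infty\qquad(x\in K).
\]
Fix $K_0$ as in \eqref{dens}, and put $D(R)=\sum_{\rho(n)\le R}|c_n|$. Let $M>|c_0|$ be a large parameter. The positive constants $C,C_i,b_i,\theta,h_0$ below do not depend on $M$.

\emph{Step 1: a set of peaks.} Choose $N$ so that $\max_{R\le N}S_R>M$ on $K$ outside a set of measure less than $\gamma$. Delete from the series all terms with $\rho(n)>N$. The partial sums remain non-negative on $K$, and $|S_R|\le D(R)$ on $\TT^d$. Define
\[
W(z)=\max_{\lambda\in\Sigma,\ \lambda\le N}\frac1\lambda\log^+\frac{|S_\lambda(z)|}{M},\qquad z\in\CC^d .
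\]
Then
\begin{equation}\label{bound}
|S_R(z)|\le Me^{RW(z)}\qquad(R\ge0,\ z\in\CC^d).
\end{equation}
The degree of $S_\lambda$ in each variable is at most $\lambda$, so Lemma~\ref{lip} applies to $W$. The set
\[
E=K_0\cap G\cap\{W>0\}
\]
has measure at least $\gamma$.

For $x\in E$ let $\lambda=\lambda(x)$ attain the maximum defining $W(x)$, and put $h=\lambda W(x)>0$. Since $D(\lambda)>M$, we have $\lambda(x)\to\infty$ as $M\to\infty$, uniformly on $E$. The entire function
\[
F(z)=\frac{S_\lambda(x+z/\lambda)}{Me^h}
\]
satisfies $F(0)=1$ and $|F(z)|\le e^{C|z|}$. By Cauchy's estimates there is $\theta\in(0,1)$ such that
\begin{equation}\label{peak}
F(y)\ge\tfrac12\qquad(y\in\RR^d,\ |y|\le\theta).
\end{equation}

\emph{Step 2: the peaks have height $O(M)$.} Fix $x\in E$ and consider
\[
g(R)=\int S_R(x+y/R)\,\nu(y)\,dy .
\]
By \eqref{kill}, $g$ is continuous on $(0,\infty)$. For $R\notin\Sigma$, integration by parts gives
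\[
g'(R)=\frac1R\int S_R(x+y/R)\,\operatorname{div}(y\nu(y))\,dy .
\]
Since $x\in G$, \eqref{bound} shows that $|g(R)|$ and $R|g'(R)|$ are at most $C_1Me^{RW(x)}$. Integrating from $\lambda/2$ to $\lambda$, we get
\[
|g(\lambda)|\le C_1Me^h\big(e^{-h/2}+2/h\big).
\]
On the other hand, $g(\lambda)=Me^h\int F\nu$. On the support of $\nu$ we have $|F|\le e^{Ca}$, and $F(y)\ge0$ unless $x+y/\lambda\notin K$. By \eqref{dens} and \eqref{peak}, $g(\lambda)\ge b_1Me^h$ for large $M$. Comparing the two estimates gives
\[
\lambda(x)W(x)=h\le h_0\qquad(x\in E).
\]

\emph{Step 3: stopping at the peaks.} For large $M$ apply Lemma~\ref{cover} with $r(x)=1/\lambda(x)$ and $L=2a$. Apply Lemma~\ref{stop} to the resulting $\omega$, and write $T(x,y)=S_{1/s(x,y)}(x)$. For $|y|\le a$ this function has four properties.

\begin{itemize}
\item If $x\in K$, then $T\ge0$.
\item For all $x$ we have $|T|\le Me^{W(x)/s}\le C_2M$, because $s\ge\frac23\omega(x)$ and $W\le(h_0+2aC)\omega$.
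\item If $\dist(x,K)\ge\eta>0$, then $1/s\le3a/\eta$, so $|T|\le D(3a/\eta)$.
\item If $|x-x_j|\le\theta r_j$, then $T\ge M/2$. Indeed, $x-r_jy$ is within $2ar_j$ of $x_j$, where $\omega=r_j$. Thus $s(x,y)=r_j$, and \eqref{peak} applies.
\end{itemize}
The balls in the last property are disjoint, and their total measure is at least some $b_2>0$. Lemma~\ref{stop} now yields
\[
c_0\ge\tfrac12b_2M-C_2M\,\mm\{0<\dist(\cdot,K)<\eta\}-D(3a/\eta).
\]
The measure on the right tends to zero with $\eta$. Fix $\eta$ so that it is less than $b_2/4C_2$, and let $M\to\infty$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{repr}}
Necessity follows from Theorem~\ref{main}. Sufficiency is proved by the usual construction, which we include in order to cover all our norms.

Let $P$ be a polynomial on $\TT^d$, let $Q$ be given by Lemma~\ref{poly}, and put $H(x)=P(x)Q(rx_1)$ for a large integer $r$. We have $\big|\rho(n+rje_1)-r|j|\rho(e_1)\big|\le\rho(n)$. So a partial sum of $H$ consists of $P$ times a partial sum of $Q(rx_1)$, together with parts of at most two further blocks. Hence
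\begin{equation}\label{block}
\sup_R|S_R(H;x)|\le C_0|P(x)|/\epsilon+2\delta\|\widehat P\|_1
\end{equation}
with an absolute $C_0$.

Given a finite measurable $f$, choose inductively $P_k$ within $4^{-k}$ of $f-\sum_{i<k}H_i$ outside a set of measure $2^{-k}$. Form $H_k$ from $P_k$ with $\epsilon=2^{-k}$ and $\delta\|\widehat{P_k}\|_1<4^{-k}$. Take $r$ so large that its frequencies exceed all earlier ones in the norm $\rho$. By the Borel--Cantelli lemma, for a.e.\ $x$ we have $\sum H_k(x)=f(x)$ and $P_k(x)=O(4^{-k})$. By \eqref{block} all partial sums converge to $f$ a.e. It remains to take real parts. \qed

\section{Proof for Lacunary Partial Sums}

Here we prove Theorem~\ref{lac}. A whole lacunary block satisfies no local identity like \eqref{kill}. We replace it by an estimate showing that, at sufficiently many points, the spectral gap of each block is visible locally.

Passing to a subsequence, assume that $2\le n_{k+1}/n_k\le1/\kappa$ for some $\kappa>0$. Fix
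\[
\epsilon=\kappa/100,\qquad\delta=\epsilon^3/64 .
\]
Write $T_k=S_{n_k}$, $P_0=0$, and
\[
P_k(z)=2\sum_{n_{k-1}<n\le n_k}c_ne^{inz}\qquad(k\ge1).
\]
Thus $T_k-T_{k-1}=\re P_k$ on $\RR$, and the spectrum of $P_k$ lies in $(\kappa n_k,n_k]$. For $M>0$ and an integer $N\ge1$ put
\[
W(z)=\max_{k\le N}\frac1{n_k}\log^+\frac{\max\{|T_k(z)|,|P_k(z)|\}}{M}.
\]
This function satisfies the assumptions of Lemma~\ref{lip}. From now on $y=\im z$.

\subsection{An equilibrium measure}

\begin{lem}\label{equil}
There is a probability measure $\mu$ on $\TT$, determined by $W$, such that
\begin{enumerate}
\item $\mu\le A\,\mm$, where $A$ depends only on $\kappa$;
\item $\mu\{W=0\}\le\mm\{W=0\}$;
\item $|\widehat\mu(n)|\le\delta^{-1}|n|\max_\RR W$ for $n\ne0$.
\end{enumerate}
Moreover, for $x\in\supp\mu$ and $k\le N$,
\begin{align}
\frac1\pi\int_0^\pi\log\frac{|P_k(x+re^{i\phi})|}{M}\,d\phi&\le n_k\big(W(x)-\tfrac12\kappa r\big)&&(r>0),\label{mean}\\
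\log\frac{|P_k(z)|}{M}&\le n_k\big(16\epsilon^{-2}W(x)+\epsilon|z-x|-\kappa y\big)&&(y\ge0).\label{point}
\end{align}
\end{lem}

\begin{proof}
Apply Frostman's theorem with an external field \cite[Theorem~I.1.3]{ST} to the field $-W/2\delta$ on the unit circle. It gives a probability measure $\mu$ and a constant $u_0$ such that
\[
U(z)=u_0+2\delta\int_\TT\log\Big|2\sin\frac{z-t}2\Big|\,d\mu(t)
\]
satisfies $U\ge-W$ on $\supp\mu$, and $U\le-W$ on $\RR$ outside a set of capacity zero. The function $U$ is subharmonic on $\CC$, and $U(\bar z)=U(z)$. Off the real line $U-\delta|y|$ is the Poisson integral of its boundary values, so it is at most the Poisson integral of the continuous function $-W$. The submean inequality then gives
\[
U\le-W\ \text{ on all of }\RR,\qquad U=-W\ \text{ on }\supp\mu,\qquad U\le\delta|y|\ \text{ on }\CC .
\]
By the maximum principle, $U+W\le(1+\delta)|y|$.

Fix $x\in\supp\mu$, and denote by $\langle\cdot\rangle_r$ the mean over the circle $|z-x|=r$. Jensen's formula reads
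\[
\langle U\rangle_r-U(x)=2\delta\int_0^r\mu[x-s,x+s]\,\frac{ds}s .
\]
Since $-U(x)=W(x)\le\langle W\rangle_r$, the left side is at most $(1+\delta)2r/\pi$. This gives (1). If $W(x)=0$, the left side is at most $2\delta r/\pi$. Letting $r\to0$ at a Lebesgue point, we get $d\mu/d\mm\le1$ there, and (2) follows.

By the maximum principle for logarithmic potentials \cite[Corollary~II.3.3]{ST}, the bound $U\ge-\max_\RR W$ extends from $\supp\mu$ to $\RR$. Also $U\le0$ on $\RR$, and $\widehat U(n)=-\delta\widehat\mu(n)/|n|$ for $n\ne0$. This gives (3).

Put $V=\delta|y|-U$. It is non-negative and symmetric about $\RR$, and
\begin{equation}\label{V}
\langle V\rangle_r\le W(x)+\delta r .
\end{equation}
If $P_k\not\equiv0$, the function $u=n_k^{-1}\log(|P_k|/M)+\kappa y$ is subharmonic. It is bounded above for $y\ge0$, is at most $|y|+O(1)$ for $y\le0$, and satisfies $u+U\le0$ on $\RR$. The maximum principle in each half-plane gives
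\[
u\le V+\max\{-y,0\}.
\]
Averaging over the upper semicircle and using \eqref{V}, we obtain \eqref{mean}.

Finally let $y\ge0$ and $r=|z-x|>0$. Average $u$ over the disc of radius $\epsilon r/2$ about $z$, which lies in the disc of radius $2r$ about $x$. Since $V\ge0$,
\[
u(z)\le16\epsilon^{-2}\big(W(x)+2\delta r\big)+\epsilon r/2=16\epsilon^{-2}W(x)+\epsilon r .
\]
This is \eqref{point}. The case $z=x$ is clear.
\end{proof}

\subsection{The main estimate}

\begin{lem}\label{small}
Let $K\subset\TT$ be compact, and let $T_k\ge-B$ on $K$ for all $k$, where $B\ge0$. Then $\mu(K\cap\{W>0\})\to0$ as $M\to\infty$, uniformly in $N$.
\end{lem}

\begin{proof}
Suppose not. By Lemma~\ref{equil}(1) there are $\gamma>0$ and a sequence of pairs $(M,N)$, with $M\to\infty$, for which $K\cap\{W>0\}\cap\supp\mu$ has Lebesgue measure at least $3\gamma$. We work along this sequence. With $K_0$ from \eqref{dens} and $G$ from Lemma~\ref{lip}, the set
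\[
E=K_0\cap G\cap\{W>0\}\cap\supp\mu
\]
has measure at least $\gamma$. For $x\in E$ let $k=k(x)$ attain the maximum defining $W(x)$, and put $h=n_kW(x)$. As before, $k(x)\to\infty$ uniformly.

\emph{Step 1: the peaks.} Define
\[
F(z)=\frac{T_k(x+z/n_k)}{Me^h},\quad F_-(z)=\frac{T_{k-1}(x+z/n_k)}{Me^h},\quad\psi(z)=\frac{P_k(x+z/n_k)}{Me^h}.
\]
Then $\max\{|F(0)|,|\psi(0)|\}=1$, and
\begin{equation}\label{three}
|F(z)|,\ |\psi(z)|\le e^{C|z|},\qquad|F_-(z)|\le e^{-h/2+C|z|}.
\end{equation}
We claim that there is $b_1>0$ such that, for large $M$ and all $x\in E$,
\begin{equation}\label{claim}
\max_{[-1,1]}|F_-|\ge b_1 .
\end{equation}

Otherwise, along a subsequence of the $M$'s and suitable points $x$, the three functions converge locally uniformly and the limit of $F_-$ is zero. Keep the same letters for the limits. By \eqref{dens}, $\re\psi=F\ge0$ on $\RR$. In particular $|\psi(0)|=1$.

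For an entire function $\varphi\not\equiv0$ write
\[
I(\varphi,r)=\frac1\pi\int_0^\pi\log|\varphi(re^{i\phi})|\,d\phi .
\]
This is continuous in $r>0$, and in $\varphi$ under locally uniform convergence to a non-zero limit. To see this, factor out the zeros in a disc and use Hurwitz's theorem. So \eqref{mean} gives $I(\psi,r)\le-\kappa r/2$.

Now let $\eta>0$. Except for a discrete set of $r$, the quantity $\pi r\,\partial_rI(\psi+\eta,r)$ is the increment of $\arg(\psi+\eta)$ along the semicircle. Along the diameter the argument changes by less than $\pi$, since the real part is positive there. By the argument principle, $r\,\partial_rI(\psi+\eta,r)\ge-1$. Integrating and letting $\eta\to0$, we get
\[
I(\psi,r)\ge I(\psi,1)-\log r\qquad(r\ge1).
\]
For large $r$ the two bounds are incompatible. This proves \eqref{claim}.

By \eqref{three} and \eqref{claim}, $h$ is at most a constant $h_0$. By Cauchy's estimates, $|F_-|\ge b_1/2$ on a subinterval of $[-1,1]$ of fixed length. For large $M$ the corresponding interval of $\TT$ meets $K$, by \eqref{dens}, and so $F_-$ is positive on it.

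Put $r(x)=1/n_{k(x)-1}$. We have shown that $W(x)\le h_0r(x)$, and that
\begin{equation}\label{int}
T_{k(x)-1}\ge\tfrac12b_1M\ \text{ on an interval }J(x)\subset[x-r(x),x+r(x)]
\end{equation}
of length at least $b_2r(x)$.

\emph{Step 2: smooth stopping.} Let $p$ be a large integer and $L=8ep/\kappa$. The constants $b_i,C,C_1,h_0$ depend on neither $M$ nor $p$. For large $M$ take $x_j,r_j,\omega$ from Lemma~\ref{cover}.

We use cutoff functions of Ehrenpreis type. Let $\chi_k$ be the indicator of $\{n_k\omega\le1\}$ convolved $p$ times with the uniform density on $|t|\le L/(4pn_k)$. Then $0\le\chi_k\le1$, and
\[
\chi_k=1\ \text{ where }n_k\omega\le\tfrac34,\qquad\chi_k=0\ \text{ where }n_k\omega>\tfrac54,\qquad\|\chi_k^{(p)}\|_\infty\le\Big(\frac{4pn_k}L\Big)^p .
\]
Since $n_{k+1}\ge2n_k$, we have $\chi_k\ge\chi_{k+1}$, and the sets $\Gamma_k=\{\frac34\le n_k\omega\le\frac54\}$ are disjoint. Also $\chi_k=0$ for $k\ge N$, because $\omega\ge1/n_{N-1}$. Put
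\begin{equation}\label{sbp}
T=\sum_{k\ge0}T_k(\chi_k-\chi_{k+1})=T_0\chi_0+\re\sum_{k\ge1}P_k\chi_k .
\end{equation}

In the first sum the weights are non-negative with total at most $1$, and only indices with $n_k\omega\le\frac54$ occur. Hence $T\ge-B$ on $K$, and $|T|\le Me^{2(h_0+CL)}$ everywhere. Where $\dist(\cdot,K)\ge\eta>0$, the function $T$ is bounded independently of $M$.

On $J(x_j)$ we have $\chi_{k(x_j)-1}=1$ and $\chi_{k(x_j)}=0$, by Lemma~\ref{cover}(1). So $T\ge b_1M/2$ there, by \eqref{int}. These intervals are disjoint, and their total length is at least a constant times $1/L$. Letting $M\to\infty$ and then $\eta\to0$, we get
\begin{equation}\label{lower}
\liminf_{M\to\infty}\frac1M\int T\,d\mm\ge\frac{b_3}L .
\end{equation}

\emph{Step 3: the error of smooth stopping.} The function
\[
\Phi_k(t)=i^{-p}\int_0^\infty\frac{y^{p-1}}{(p-1)!}P_k(t+iy)\,dy
\]
is periodic, and $\Phi_k^{(p)}=P_k$. Let $t\in\Gamma_k$. By the formula for $\omega$ there is $j$ with $n_kr_j\le2$ and $n_k|t-x_j|\le2L$. Estimate \eqref{point} at $x_j$ gives
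\[
|P_k(t+iy)|\le C_1Me^{2\epsilon L}e^{-\kappa n_ky/2},\qquad\text{hence}\qquad|\Phi_k(t)|\le C_1Me^{2\epsilon L}\Big(\frac2{\kappa n_k}\Big)^p .
\]
The derivative $\chi_k^{(p)}$ vanishes outside $\Gamma_k$. Integrating by parts $p$ times, and using $2\epsilon L\le p/2$, we find
\[
\Big|\int P_k\chi_k\,d\mm\Big|\le C_1Me^{2\epsilon L}\Big(\frac{8p}{\kappa L}\Big)^p\mm\Gamma_k\le C_1Me^{-p/2}\,\mm\Gamma_k .
\]
Sum over $k$. By \eqref{sbp} and \eqref{lower}, $b_3\kappa/(8ep)\le C_1e^{-p/2}$. This is false for large $p$.
\end{proof}

\subsection{Proof of Theorem \ref{lac}}
Assume (a), and suppose that $T_k\to+\infty$ on a set of positive measure. The convergence is uniform on some compact $K$ with $\mm K>0$. For each $M$ choose $N$ so that $W>0$ on $K$. By Lemma~\ref{small}, $\mu K\to0$ as $M\to\infty$. But (a) implies that $\max_\RR W\to0$, uniformly in $N$. By Lemma~\ref{equil}(1) and (3), the densities $d\mu/d\mm$ tend to $1$ in the weak-star topology of $L^\infty$. So $\mu K\to\mm K$, a contradiction.

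Assume (b). Up to a set of arbitrarily small measure, $\TT$ is covered by two compact sets, with the $T_k$ uniformly bounded below on one and above on the other. Changing the sign of the series affects neither $W$ nor $\mu$. So Lemma~\ref{small} and Lemma~\ref{equil}(1) give $\mu\{W>0\}\to0$ as $M\to\infty$, uniformly in $N$. By Lemma~\ref{equil}(2), $\mm\{W=0\}\to1$ uniformly in $N$. Thus $\mm\{\sup_k|T_k|\le M\}\to1$, and the $T_k$ are bounded a.e. \qed

\section{Proofs for the Analytic Case}

\subsection{Proof of Theorem \ref{abel}}
Again assume that $2\le n_{k+1}/n_k\le1/\kappa$, and now put $P_k=S_{n_k}-S_{n_{k-1}}$. We use the Remez inequality \cite[Theorem~5.1.2]{BE}: a real trigonometric polynomial of degree $n$, bounded by $1$ outside a set of length $s\le\pi/2$, is bounded by $e^{4ns}$ everywhere. Since $P_k\to0$ in measure, this gives $\log^+\|P_k\|_\infty=o(n_k)$. Hence $F(z)=\sum c_ne^{inz}$ converges for $y>0$.

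Let $\gamma>0$. Choose a compact $K$ with $\mm K>1-\gamma$, and numbers $\epsilon_k\to0$ with $\epsilon_k\ge1/k$, such that $|P_k|\le\epsilon_k$ on $K$. The functions
\[
v_k=\frac1{n_k}\log^+\frac{|P_k|}{\epsilon_k}
\]
vanish on $K$ and tend to zero uniformly on $\RR$. Apply Lemma~\ref{lip} to $\max_{k\le N}v_k$. The resulting sets $G\cap K$ decrease with $N$. Their intersection $K_1$ is compact, $\mm K_1\ge1-2\gamma$, and
\begin{equation}\label{loc}
|P_k(x+w)|\le\epsilon_ke^{Cn_k|w|}\qquad(x\in K_1,\ w\in\CC,\ k\ge1).
\end{equation}
In particular $v_k\le C\dist(\cdot,K_1)$ on $\RR$. By Marcinkiewicz's theorem \cite[ch.~IV, \S2]{Zy}, the integral $\int_\RR\dist(t,K_1)|t-x|^{-2}dt$ is finite for a.e.\ $x\in K_1$. Fix such an $x$, at which also $S_{n_k}(x)\to f(x)$. By dominated convergence, $\int_\RR v_k(t)|t-x|^{-2}dt\to0$.

Let $z$ lie in the angle $|z-x|\le\alpha y$. Then $|t-x|\le(1+\alpha)|t-z|$ for real $t$. The function $P_k(z)e^{-i\kappa n_kz}$ is bounded in the upper half-plane, so
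\[
\frac1{n_k}\log\frac{|P_k(z)|}{\epsilon_k}+\kappa y\le\frac y\pi\int_\RR\frac{v_k(t)}{|t-z|^2}\,dt\le\frac{\kappa y}2
\]
for all $k$ greater than some $k_0(x,\alpha)$. If $n_ky\le1$, then \eqref{loc} and Cauchy's estimates give $|P_k(z)-P_k(x)|\le C_\alpha\epsilon_kn_ky$. Let $l$ be the last index with $n_ly\le1$. For small $y$,
\[
|F(z)-S_{n_l}(x)|\le|S_{n_0}(z)-S_{n_0}(x)|+C_\alpha\sum_{1\le k\le l}\epsilon_kn_ky+\sum_{k>l}\epsilon_ke^{-\kappa n_ky/2}.
\]
The right side tends to zero with $y$, since $\epsilon_k\to0$ and $n_{k+1}\ge2n_k$. So $F(z)\to f(x)$ in the angle. As $\gamma$ was arbitrary, this holds for a.e.\ $x$. The last assertion follows from the Lusin--Privalov theorem \cite[ch.~XIV, \S1]{Zy}: an analytic function with non-tangential limit zero on a set of positive measure vanishes identically. \qed

\subsection{Proof of Theorem \ref{equiv}}
Suppose that the ratios are bounded. Theorem~\ref{abel} excludes (3), and also (2), since the indicator of a half-circle cannot be represented. Theorem~\ref{lac} excludes (4).

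Now assume (1). Given a finite measurable $g$ and $\eta>0$, choose a polynomial $P$ close to $g$ in measure. Then choose $Q_+$, and finally $Q$, from Lemma~\ref{poly}. With small enough parameters, the polynomial
\[
H(t)=P(t)\,Q(t)\,Q_+(2mt)
\]
satisfies, for every integer $m\ge1$,
\[
\mm\{|H-g|>\eta\}<\eta,\qquad\|\widehat H\|_\infty\le\|\widehat P\|_1\|\widehat{Q_+}\|_1\|\widehat Q\|_\infty<\eta .
\]
For $m>\deg(PQ)$ its spectrum lies in $(m,(2\deg Q_++1)m]$. So there are arbitrarily large $k$ for which the choice $m=n_k$ places the spectrum in $(n_k,n_{k+1}]$.

Let $f_1,f_2,\dots$ be finite measurable functions. Construct $H_j$ in this way from $g=f_j-\sum_{i<j}H_i$ and $\eta=2^{-j}$, using increasing values of $k$. The series $\sum H_j$ has frequencies greater than $1$ and coefficients tending to zero. Each of its sums $S_{n_k}$ consists of whole blocks $H_i$, and $\sum_{i\le j}H_i-f_j\to0$ a.e.

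The choice $f_j=f$ gives (2). Representing $e^{it}$ and subtracting it gives (3). Taking $f_j=j$ and passing to real parts gives (4). \qed

\end{document}
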